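\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sC}{\mathsf C}
\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bt}{\mathbf t}
\newcommand{\oB}{\overline B}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cross}{cr}
\DeclareMathOperator{\NR}{NR}
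\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Good}{Good}

\begin{document}
\title{Geodesic networks of degree four in Liouville quantum gravity\\ via steering of geodesic arms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $\gamma$-Liouville quantum gravity (LQG) metric is a random metric on the plane built from the Gaussian free field. Two typical points are joined by one geodesic. Exceptional pairs are joined by several, whose union is called a geodesic network. Dauvergne \cite{Dau} showed that exactly $27$ networks occur in the directed landscape, and singled out two more, each with an endpoint of degree four, that might occur in LQG. Gwynne \cite{Gw} had earlier suggested that, for every $\gamma$, the networks of LQG are those of the Brownian map.

We prove that both additional networks occur almost surely for all sufficiently small $\gamma$, and that their sets of endpoint pairs have Hausdorff dimension tending to $1$ as $\gamma\to0$. One of them consists of four disjoint geodesics between two points, which is impossible in the Brownian map. The list of geodesic networks therefore depends on $\gamma$.

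The main ingredient is a way of keeping four geodesics in separate cones across all scales at a small cost in dimension, based on an approximate reflection symmetry of the field in thin sectors.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Several models of planar random geometry give rise to a random fractal notion of distance. Three central examples are the Brownian map, the directed landscape, and the LQG metrics indexed by $\gamma\in(0,2)$. The case $\gamma=\sqrt{8/3}$ of the last family describes the Brownian map \cite{MS}. These models have different exponents, but their geodesics look much alike. In particular, geodesics to a typical point merge before reaching it \cite{LG10,GMc}. It is natural to ask how far the resemblance goes, and whether the possible \emph{topological} arrangements of geodesics depend on $\gamma$ at all. We first recall the model.

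\subsection{The LQG metric}

Let $h$ be the whole-plane Gaussian free field (GFF), normalized to have average zero on the unit circle. Let $d_\gamma$ be the LQG dimension exponent of \cite{DG}, and put
\[
\xi=\frac{\gamma}{d_\gamma},\qquad Q=\frac2\gamma+\frac\gamma2 .
\]
The $\gamma$-LQG metric $D=D_h$, constructed in \cite{DDDF,GM}, is the renormalized limit in probability of the metrics $e^{\xi h^*_\varepsilon}|dz|$, where $h^*_\varepsilon$ is a heat kernel mollification of $h$. A \emph{geodesic} is a path whose length equals the distance between its endpoints.

\medskip\noindent\textbf{Geodesic networks:}
The network from $z$ to $w$ is the union of all geodesics from $z$ to $w$, viewed as a directed graph. A point is a \emph{$k$-star} if $k$ otherwise disjoint geodesics start from it. Thus an endpoint of degree $k$ in a network is a $k$-star.

In the Brownian map, Le Gall \cite{LG10} described the networks with a typical endpoint, and Angel, Kolesnik and Miermont \cite{AKM} found those occurring for a dense set of pairs. Miller and Qian \cite{MQb} treated all pairs and reduced the possibilities to a finite list. Their results, with \cite{LG22}, also give the dimensions of the sets of stars.

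For general $\gamma$, Gwynne \cite{Gw} showed that the networks with a typical endpoint, and the dense networks, are the same as in the Brownian map. He asked for a full classification and offered the guess that the whole list is the Brownian one for every $\gamma$; see \cite[Question 1.9]{Gw} and the discussion after it.

Dauvergne \cite{Dau} then classified the networks of the directed landscape, finding exactly $27$. In \cite[Section 1.2]{Dau} he conjectured that $\gamma$-LQG has $27$, $28$ or $29$ networks. The two possible additions are shown in Figure \ref{fig}. He predicted that each occurs when the dimension of the set of $4$-stars is large enough. To our knowledge, neither was known to occur for any $\gamma$.

More recently, Bhatia and Kavvadias \cite{BK} proved strong confluence of geodesics for all $\gamma$, and Bhatia, Gwynne and Harper \cite{BGH} showed that $3$-stars have dimension at least two. The latter argument is topological and applies to a broad class of planar metrics. No argument of that generality can produce four disjoint geodesics between two points, because the Brownian map has none. Moreover, the exact descriptions used for the Brownian map and the directed landscape are unavailable when $\gamma\ne\sqrt{8/3}$.

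\medskip\noindent\textbf{We show that both networks occur when $\gamma$ is small, and we find the limiting dimension of their sets of endpoints.}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[thick]
\foreach \a in {-65,-22,22,65} \draw (0,0) to[bend left=\a] (4,0);
\fill (0,0) circle (2pt) node[left]{$z$};
\fill (4,0) circle (2pt) node[right]{$w$};
\foreach \a in {-65,-22} \draw (6.5,0) to[bend left=\a] (10.5,0);
\draw (6.5,0) to[bend left=50] (9.2,0.6);
\draw (6.5,0) -- (9.2,0.6) -- (10.5,0);
\fill (6.5,0) circle (2pt) node[left]{$z$};
\fill (9.2,0.6) circle (2pt);
\fill (10.5,0) circle (2pt) node[right]{$w$};
\end{tikzpicture}
\caption{The networks with endpoint degrees $(4,4)$ and $(4,3)$.}\label{fig}
\end{figure}

\section{Main results}

\subsection{The two networks of degree four}

Consider pairs $(z,w)\in\C^2$ joined by exactly four geodesics $P_1,\dots,P_4$. Let $\cN_{4,4}$ be the set of such pairs for which any two of the geodesics meet only at $z$ and $w$. Let $\cN_{4,3}$ be defined in the same way, except that $P_3\cap P_4$ consists of $z$ and a non-trivial final segment. We write $\dim$ for Euclidean Hausdorff dimension.

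\begin{theorem}\label{thm:main}
There is $\gamma_0>0$ such that for each $\gamma\in(0,\gamma_0)$, the dimensions of $\cN_{4,4}$ and $\cN_{4,3}$ are almost surely constant, and both lie in
\[
\big[\,1-\gamma^{1/10},\ 1+6\gamma\,\big].
\]
In particular, both networks occur almost surely.
\end{theorem}

By the H\"older bounds \eqref{eq:holder} below, the dimensions with respect to the LQG metric also tend to $1$.

In the Brownian map, no pair of points is joined by a network with endpoint degrees $I,J$ and $K$ splitting points when $I+2J+K>11$; this is part of \cite[Theorem 1.5]{MQb}. Taking $I=J=4$ and $K=0$, we see that the guess in \cite{Gw} is false.

\begin{cor}
For $\gamma<\gamma_0$, the $\gamma$-LQG metric almost surely has a geodesic network that almost surely does not occur in the Brownian map.
\end{cor}

We do not estimate $\gamma_0$. Nor do we address the other parts of Dauvergne's conjecture, such as the absence of further networks.

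\subsection{Key ideas in the proofs}

Four routes from $z$ to $w$ tie when three equations hold, and $(z,w)$ has four real coordinates. This accounts for the dimension $1$, in line with the counting in \cite{Dau}. The upper bound follows from this count by perturbing the field with bump functions, as in \cite{Gw}.

For the lower bound we need many points at which four geodesics stay apart. As $\gamma\to0$, the metric converges to the Euclidean one \cite{Kav}. This alone is not enough: for each fixed $\gamma$, small changes of direction add up over many scales and make geodesics merge.

\medskip\noindent\textbf{Straightness:}
We show that a geodesic heading to a given point turns by $O(\gamma^{0.62})$ per scale. Distances fluctuate by about $\gamma$, which by the usual comparison with curvature (as in \cite{NP}) gives only $\gamma^{1/2}$. We gain by noting that nearly parallel paths have strongly correlated lengths.

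\medskip\noindent\textbf{Steering:}
We fix four cones and group the scales into blocks of $\gamma^{-0.3}$. In each block we start a barrier path on each of the eight sides of the cones. Reflecting the field in a thin sector around one side barely changes its law. Hence all eight barriers drift inward with probability bounded below.

Small errors remain at the junctions between blocks. We correct them by lowering the field along thin valleys just inside the cones, at a Cameron--Martin cost of order $\gamma^{-0.17}$. Since this is much smaller than the length of a block, we lose little dimension.

\medskip\noindent\textbf{Level sets:}
We join two such families of points by four channels, using bump functions in the manner of \cite{GM}, and give three channels an adjustable toll. The pairs at which the routes tie form a level set of a map $\tau:\R^4\to\R^3$. We bound the energy of a measure on this level set after averaging over the level, as in the slicing arguments of \cite[Chapter 10]{Mat}. Measures on level sets of a difference of distances, with the level randomized by Gaussian resampling, were used for the directed landscape in \cite{GZ}.

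\bigskip\noindent{\large\textbf{Organization.}}
Section \ref{sec:prelim} collects known inputs and an anticoncentration bound. Section \ref{sec:straight} gives the straightness estimates, and Section \ref{sec:star} carries out the steering. Theorem \ref{thm:main} is proved in Section \ref{sec:dim}. The concentration estimate behind Section \ref{sec:straight} is proved in Appendix \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

From now on $\gamma$ is sufficiently small, and $o(1)$ refers to $\gamma\to0$. Constants $C,c>0$ do not depend on $\gamma$ unless we say so. An event has \emph{overwhelming probability} if it fails with probability $O(\gamma^A)$ for every $A$.

Balls $B(x,r)$ are open and Euclidean, and $kB$ is the concentric dilate of $B$. A point on a path comes with its time, and $P[u,v]$ is the subpath from $u$ to $v$. Events defined below by quantifying over paths are universally measurable, and all $\sigma$-algebras are completed.

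\subsection{The Gaussian free field}

We use the following standard facts; see \cite{BP}. Modulo additive constants, the law of $h$ is invariant under all similarities of the plane, and is ergodic under translations. Given the field outside a finite union of disjoint discs or annular sectors, the field inside is a harmonic function plus independent zero-boundary GFFs. For a disc, the harmonic function is determined by the field in any outer collar. We write $h_r(x)$ for the average of $h$ on $\partial B(x,r)$.

Let $\|f\|_\nabla^2=\frac1{2\pi}\int|\nabla f|^2$. For $f\in C_c^\infty$, the laws of $h+f$ and $h$ modulo constants are equivalent. The density has second moment $e^{\|f\|_\nabla^2}$, and the total variation distance is at most $\|f\|_\nabla$. The same holds for a zero-boundary GFF when $f$ is supported in its domain.

\subsection{Basic properties of the metric}

Write $\len P$ for the $D$-length of $P$ and $\len_{h+f}P$ for its $D_{h+f}$-length. Let $D(x,y;U)$ be the infimum of lengths of paths from $x$ to $y$ in $U$. The following hold almost surely \cite{GM,DFGPS}.
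\begin{itemize}
\item $D$ is a length metric inducing the Euclidean topology, and closed $D$-bounded sets are compact. The geodesic between two fixed points is unique \cite[Theorem 1.2]{MQa}.
\item (Locality.) For a fixed open set $U$, the metric $D(\cdot,\cdot;U)$ is determined by $h|_U$.
\item (Weyl scaling.) For every continuous $f$, $\len_{h+f}P$ is the integral of $e^{\xi f}$ along $P$ against $D$-length.
\item (Covariance.) For a fixed similarity $\phi$ of ratio $r$, $D_h(\phi(x),\phi(y))=r^{\xi Q}D_{h\circ\phi}(x,y)$.
\end{itemize}
Covariance includes reflections, since these commute with the mollification that defines $D$.

By \cite[Theorem 1.2]{DG}, $2\le d_\gamma\le2+\gamma^2/2+\sqrt2\gamma$. So $\xi\sim\gamma/2$, and $a:=\xi Q$ satisfies
\begin{equation}\label{eq:a}
-\gamma^2/4\le 1-a\le\gamma .
\end{equation}
By \cite[Theorems 1.8 and 1.9]{DFGPS}, $\E[D(0,1)^k]<\infty$ for all real $k<4d_\gamma/\gamma^2$. We multiply the metric by a deterministic constant so that $\E\log D(0,1)=0$.

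By \cite[Theorem 1.7]{DFGPS}, the identity map from the Euclidean metric to $D$ is locally H\"older with any exponent below $\xi(Q-2)$, and its inverse with any exponent below $1/(\xi(Q+2))$. Hence for each bounded set there is an almost surely finite $\Xi$ such that, on that set,
\begin{equation}\label{eq:holder}
\Xi^{-1}|x-y|^{1+2\gamma}\le D(x,y)\le \Xi|x-y|^{1-2\gamma}.
\end{equation}

The next result is used only for $\cN_{4,3}$.

\begin{theorem}[{\cite[Theorem 2]{BK}}]\label{thm:BK}
Almost surely, if geodesics $P_n$ converge to a geodesic $P$ in the Hausdorff sense, then for every $\varepsilon>0$ and all large $n$, the sets $P_n$ and $P$ agree outside the $\varepsilon$-balls around the endpoints of $P$.
\end{theorem}

\subsection{Near ties}

For a ball $B$, let $\cross(B)=D(\partial B,\partial(2B))$, and let $\cG_B$ be generated by the field outside the closure of $\frac52B$. The lengths of paths avoiding $3B$ are $\cG_B$-measurable.

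\begin{lemma}\label{lem:anti}
Suppose that $3B$ is disjoint from the circle on which $h$ is normalized. Let $f$ be a $\cG_B$-measurable continuous function vanishing on $3B$. Let $T$ be the infimum of $\len_{h+f}$ over a fixed family of paths, each meeting both $B$ and $\C\setminus2B$. For every $\cG_B$-measurable $T'$ and every $\varepsilon>0$,
\[
\PP\big[\,T<\infty,\ |T-T'|\le\varepsilon\cross(B)\mid\cG_B\big]\le C\varepsilon/\gamma .
\]
\end{lemma}

\begin{proof}
We may assume $\varepsilon\le1/2$. Take a smooth $\varphi\ge0$, equal to $1$ on $2B$ and supported in $\frac52B$, with $\|\varphi\|_\nabla$ a universal constant. Write $h=h'+g\varphi$, where $g$ is Gaussian with variance $\|\varphi\|_\nabla^{-2}$ and is independent of $h'$. Condition on $h'$, which determines $\cG_B$, and regard $T$ and $\cross(B)$ as functions of $g$.

We have $\cross(g)=e^{\xi g}\cross(0)$. Every path in the family crosses $2B\setminus B$, so $T(g')-T(g)\ge\cross(g')-\cross(g)$ for $g'>g$. If the event holds at both $g$ and $g'$, then $e^{\xi(g'-g)}\le(1+\varepsilon)/(1-\varepsilon)$. Thus the event confines $g$ to an interval of length $3\varepsilon/\xi$.
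\end{proof}

\section{Straightness of geodesics}\label{sec:straight}

We fix the parameters
\begin{equation}\label{eq:param}
\sigma=\gamma^{0.62},\quad \kappa=\gamma^{0.61},\quad \zeta=\gamma^{0.31},\quad \ell=\gamma^{-0.3},\quad b=(\log\gamma)^2,\quad \delta=\gamma^{0.11}.
\end{equation}
Here $\sigma$ bounds the turning per scale, $\kappa$ is the width of a valley, and $\zeta$ is the width of a reflected sector. The length of a block is $\ell$, and $b$ is a buffer. We will use that $\sigma b\ll\kappa$, $\sigma\ell\ll\zeta$, $\zeta\ell\ll1$, and that $e^{-b}$ is smaller than any power of $\gamma$.

For distinct points $x,v,y$, measure the cost of a detour through $v$ by
\[
F(x,v,y)=\log\frac{D(x,v)+D(v,y)}{D(x,y)},\qquad F_0(x,v,y)=\log\frac{|x-v|+|v-y|}{|x-y|}.
\]
If $F_0\le\beta^2\le1$, then $v$ is within $C\beta|x-y|$ of the segment $[x,y]$.

\begin{prop}\label{prop:conc}
Fix $R\ge20$. With overwhelming probability the following hold.
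\begin{enumerate}[(i)]
\item $\big|D(x,y)-|x-y|\big|\le\gamma^{0.999}$ for all $x,y\in B(0,R)$.
\item $F_0/2-\sigma^2\le F\le2F_0+\sigma^2$ for all triples in $\oB(0,1)$ with mutual distances at least $1/100$.
\end{enumerate}
\end{prop}

We defer the proof to Appendix \ref{sec:app}. Let $\lambda_j=\exp(aj+\xi h_{e^j}(0))$. By covariance, $\lambda_j^{-1}D(e^j\cdot,e^j\cdot)$ has the law of $D$. Let $\cR$ be the event that, for all integers $|j|\le3\ell$, this metric satisfies (i) with $R=20$ and (ii), and $|\log\lambda_j-j|\le0.01$. By \eqref{eq:a} and a Gaussian tail bound, $\cR$ has overwhelming probability.

On $\cR$, the following hold for $e^{-2\ell}\le\rho\le e^{2\ell}$.
\begin{enumerate}[(R1)]
\item For $x,y\in\oB(0,\rho)$, we have $0.9|x-y|-\gamma^{0.9}\rho\le D(x,y)\le1.1|x-y|+\gamma^{0.9}\rho$.
\item The inequalities in (ii) hold for triples in $\oB(0,\rho)$ with mutual distances at least $\rho/30$.
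\item Geodesics between points of $\oB(0,\rho)$ have length at most $2.3\rho$ and stay in $B(0,3\rho)$. Any two points of $\partial B(0,\rho)$ are joined in $\{\rho/2<|x|<2\rho\}$ by a path of length at most $4\rho$.
\end{enumerate}
Property (R3) follows from the bounds in (R1). For its second part, concatenate geodesics between at most $41$ equally spaced points of the shorter arc.

We call $-\log|x|$ the \emph{depth} of $x$ and $\arg x$ its \emph{angle}. Let $U$ be the annulus of depths $(t,t')$, with $-\ell\le t<t'\le\ell$. On $\cR$, for points $x,y$ with depths in $[t+2,t'-2]$,
\begin{equation}\label{eq:hole}
D(x,y;U)\le D(x,y)+11e^{-t'} .
\end{equation}
Indeed, by (R3) a geodesic from $x$ to $y$ does not reach depth $t$, and it can be rerouted between its first and last visits to depth $t'-1$.

\begin{lemma}\label{lem:angle}
Assume $\cR$. Let $\sigma\le\beta\le\gamma^{0.6}$ and $\rho\ge e^{-\ell}$. Let $P$ be a path in $B(0,e^\ell)$ ending at a point $y$ with $|y|\le\gamma\rho$. Suppose that
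\[
\len P[u,y]\le D(u,y)+\beta^2|u|\quad\text{for every $u$ on $P$ with $|u|\ge\rho$.}
\]
Then $|\arg(u/u')|\le C\beta(1+\log|u/u'|)$ for all $u,u'$ on $P$ with $\rho\le|u'|\le|u|$.
\end{lemma}

\begin{proof}
By passing through intermediate radii, it is enough to treat $|u|\le2|u'|$. Let $v$ be the last point of $P$ with modulus $|u'|/2$. It comes after both $u$ and $u'$. The hypothesis and (R1) give $F(u,v,y)\le2\beta^2$. The three points have mutual distances at least $|u|/5$, so (R2) gives $F_0(u,v,y)\le6\beta^2$.

Thus $v$ is within $C\beta|u|$ of $[u,y]$, and hence of $[u,0]$. So $|\arg(u/v)|\le C\beta$. The same argument applies to $u'$.
\end{proof}

\section{Constructing the four-arm weights}\label{sec:star}

Let $\alpha=10^{-4}$ and $\theta_i=i\pi/5$ for $1\le i\le4$. Let $\sC_i$ be the closed cone with apex $0$ and angles within $2\alpha$ of $\theta_i$.

For an open set $U$, call a path $P$ \emph{$U$-taut} if $\len P[u,v]\le D(u,v;U)$ whenever $u,v$ are points of $P$ lying in $U$. Such a path is also $U'$-taut for every open $U'\subset U$. We use this notion because the field will later be changed outside $U$.

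\begin{prop}\label{prop:star}
There are jointly measurable random variables $L_n(z)\ge0$, for $n\ge1$ and $z\in\C$, each determined by $h|_{B(z,1)}$ modulo constants, with the following properties.
\begin{enumerate}[(a)]
\item For each $z$, the following holds almost surely on $\{L_n(z)>0\}$. Let $P$ be a $B(z,1)$-taut path from outside $B(z,e^{-5})$ to $z$. Suppose that it first meets $\partial B(z,e^{-5})$ at an angle, seen from $z$, within $\alpha/2$ of $\theta_i$. Then it stays afterwards in $(z+\sC_i)\cup B(z,e^{-n})$.
\item $\E[L_n(z)L_n(w)]\ge1/2$ when $|z-w|>2$.
\item For $0<r<1$, we have $L_n(z)\le r^{-2\delta}L_n^r(z)$. Here $L^r_n(z)\ge0$ is determined by $h|_{B(z,r)}$ modulo constants, and has conditional mean at most $1$ given the field outside $B(z,r)$ modulo constants.
\end{enumerate}
\end{prop}

We construct the weights at $z=0$ and translate. All events in the construction are unchanged when a constant is added to $h$.

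\subsection{Blocks and successive conditioning}

For $s<s'$, let $U(s,s')$ be the annulus of depths $(s-5,s'+2b)$. An \emph{$(s,s')$-crossing} is a $U(s,s')$-taut path in $U(s,s')$ that starts at depth $s$ and stops on first reaching depth $s'+b$. Its \emph{trunk} is the part up to first reaching depth $s'$.

Let $\NR(s)$ be the event that any two points of depth $s$ are joined, within depths $(s-1,s+1)$, by a path shorter than the distance between the circles of depths $s$ and $s-3$. On this event a taut path cannot go from depth $s$ to depth $s-3$ and back. Let $\Str(s,s',\eta)$ be the event that $\NR(s)$ holds and the trunk of every $(s,s')$-crossing stays within $\eta$ of its initial angle. It is determined by $h|_{U(s,s')}$.

By (R1), (R3), \eqref{eq:hole} and Lemma \ref{lem:angle} with $\beta=\sigma$ and $\rho=e^{-s'}$,
\begin{equation}\label{eq:str}
\cR\subset\Str\big(s,s',C\sigma(s'-s+4)\big)\qquad\text{for }-\ell/2\le s<s'\le\ell-2b .
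\end{equation}

Put $I_i(\eta)=[\theta_i-\alpha+\eta,\ \theta_i+\alpha-\eta]$. Let $\cF_m$ be generated by the field outside $B(0,e^{-m\ell})$ modulo constants, and let $\fh_m$ be the harmonic part of $h$ in that ball. We define three events for each integer $m$.
\begin{itemize}
\item The \emph{junction} event is $J_m=\Str(m\ell-2b,\ m\ell+2b,\ \kappa)$.
\item The \emph{steering} event $M_m$ requires $\NR(m\ell+2b)$ and the following for each $i$. If an $(m\ell+2b,(m+1)\ell-2b)$-crossing has initial angle in $I_i(\kappa)$, then its trunk stays in $\sC_i$ and ends with angle in $I_i(2\kappa)$.
\item The \emph{safe} event $S_m$ requires $\PP[J_m^c\mid\cF_m]\le\gamma$ and $|\nabla\fh_m|\le be^{m\ell}$ on $B(0,e^{-m\ell}/2)$.
\end{itemize}
By the Markov property, $S_m$ is determined by the field at depths $(m\ell-2b-5,m\ell)$. By \eqref{eq:str} and scaling, $J_m$ has overwhelming probability, so $\PP[S_m]=1-o(1)$.

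The main estimate of this section is the following.

\begin{lemma}\label{lem:steer}
There is a deterministic smooth function $f$, supported at depths $[\ell-4b-2,\ell-4b]$, such that $\|f\|_\nabla^2\le C\gamma^{-0.17}$ and
\[
\PP[h+f\in M_0]\ge2^{-8}-o(1).
\]
\end{lemma}

We first deduce the proposition from it.

\begin{proof}[Proof of Proposition \ref{prop:star}]
Let $A_0=\Str(5,\ell-2b,\alpha/4)\cap S_1$, and let $A_m=J_m\cap M_m\cap S_{m+1}$ for $m\ge1$. Then $A_m\in\cF_{m+1}$, and $\PP[A_0]=1-o(1)$ by \eqref{eq:str}.

\medskip\noindent\textbf{Step 1.} We show that, for $m\ge1$,
\begin{equation}\label{eq:cond}
\PP[A_m\mid\cF_m]\ge e^{-\delta\ell}\quad\text{on }S_m .
\end{equation}
By scaling, it suffices to prove this bound for $A=J_0\cap M_0\cap S_1$, given $\cF_0$ and on $S_0$.

Multiply $\fh_0-\fh_0(0)$ by a cutoff equal to $1$ on $B(0,e^{-b})$ and supported in $B(0,2e^{-b})$. The product has Dirichlet norm at most $Ce^{-b}W$, where $W=\sup_{B(0,1/2)}|\nabla\fh_0|$. So, modulo constants, the conditional law of $h|_{B(0,e^{-b})}$ is within total variation distance $Ce^{-b}W$ of a fixed law. We have $\E W\le C$, and $W\le b$ on $S_0$. Hence on $S_0$ the conditional law is within $o(1)$ of the unconditional one.

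The event $\{h+f\in M_0\}\cap S_1$ is determined by this restriction. Also, adding $f$ affects neither $J_0$ nor $S_1$. Lemma \ref{lem:steer} and the first condition in $S_0$ therefore give $\PP[h+f\in A\mid\cF_0]\ge2^{-9}$ on $S_0$. By Cameron--Martin and Cauchy--Schwarz,
\[
\PP[A\mid\cF_0]\ge2^{-18}e^{-\|f\|_\nabla^2}\ge\exp(-\gamma^{-0.19})=e^{-\delta\ell}.
\]

\medskip\noindent\textbf{Step 2.} Define
\[
L_n(0)=\one_{A_0}\prod_{m=1}^n\frac{\one_{A_m}}{\PP[A_m\mid\cF_m]} .
\]
Since $A_{m-1}\subset S_m$, the bound \eqref{eq:cond} applies to each factor whenever the earlier factors are non-zero. In particular $\E[L_n(0)\mid\cF_1]=\one_{A_0}$. Using this at $z$ and then at $w$ gives $\E[L_n(z)L_n(w)]\ge1-2\PP[A_0^c]$, which proves (b).

For (c), take the least $m\ge1$ with $e^{-(m-1/2)\ell}\le r$. Then $e^{\delta\ell(m-1)}\le r^{-2\delta}$. If $m\le n$, let $L^r_n(0)$ be $\one_{S_m}$ times the factors with indices $m,\dots,n$. By the Markov property, it is determined by the field at depths greater than $m\ell-2b-5$. Its conditional mean given $\cF_m$ is $\one_{S_m}$. If $m>n$, let $L_n^r(0)=1$. In both cases the omitted factors contribute at most $e^{\delta\ell(m-1)}$.

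For (a), consider the depths
\[
5,\quad \ell-2b,\quad \ell+2b,\quad 2\ell-2b,\quad\dots,\quad n\ell+2b .
\]
The event $\NR(s)$ holds for each $s$ in this list. So after reaching depth $s$, the path $P$ stays deeper than $s-3$. For consecutive $s<s'$ in the list, the part of $P$ between its first visits to depths $s$ and $s'+b$ is therefore an $(s,s')$-crossing.

By induction, $P$ first reaches depth $m\ell-2b$ with angle in $I_i(2\kappa)$, first reaches depth $m\ell+2b$ with angle in $I_i(\kappa)$, and stays in $\sC_i$ meanwhile. After reaching depth $n\ell+2b$, it stays in $B(0,e^{-n})$.
\end{proof}

\subsection{Barriers and reflection}

It remains to prove Lemma \ref{lem:steer}. Let $\omega$ range over the eight angles $\theta_i\pm\alpha$. The \emph{offset} of a point $x$ from $\omega$ is its signed angular distance from $\omega$ towards $\theta_i$. That is, it equals $\omega-\arg x$ if $\omega=\theta_i+\alpha$, and $\arg x-\omega$ if $\omega=\theta_i-\alpha$.

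Put $s_*=\ell-6b$. Let $p_\omega$ be the point of depth $2b-5$ and angle $\omega$. Let $N_\omega$ be the closed sector with depths in $[2b-10,s_*+b]$ and angles within $\zeta$ of $\omega$.

Consider paths in $N_\omega$ from $p_\omega$ to depth $s_*+b$. Let $D_\omega^+$ be the infimum of the lengths of those having a point of depth $s_*$ with offset $\ge0$. Define $D^-_\omega$ in the same way with offset $\le0$.

\begin{lemma}\label{lem:reflect}
The event $E=\{D_\omega^+\le D_\omega^-\text{ for all }\omega\}$ has probability at least $2^{-8}-o(1)$.
\end{lemma}

\begin{proof}
Let $W_\omega$ be the open sector with depths in $(1,\ell)$ and angles within $\alpha$ of $\omega$. These sectors are disjoint. Write $h=\fh+\sum_\omega h_\omega$, where the $h_\omega$ are independent zero-boundary GFFs in the $W_\omega$, and $\fh$ is independent of them and harmonic in each sector. Let $\varrho_\omega$ be the reflection in the line of angle $\omega$.

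We use depth and angle as coordinates, which preserves the Dirichlet norm. Choose a smooth $\chi_\omega$ with values in $[0,1]$ that equals $1$ near $N_\omega$ and has $|\nabla\chi_\omega|\le C/\zeta$. We take its support in the rectangle with depths in $[2,\ell-1]$ and angles within $2\zeta$ of $\omega$. For a subset $\Omega$ of the eight angles, set
\[
h^\Omega=\fh+\sum_{\omega\notin\Omega}h_\omega+\sum_{\omega\in\Omega}h_\omega\circ\varrho_\omega,\qquad
g=\sum_{\omega\in\Omega}\chi_\omega\,(\fh\circ\varrho_\omega-\fh).
\]
Given $\fh$, the field $h^\Omega$ has the same law as $h$.

The rectangle is at distance at least $\alpha/2$ from $\partial W_\omega$. By the mean value property, a first derivative of $\fh$ at a point of the rectangle is a conditional expectation of $h$ tested against a smooth mean-zero function on scale $\alpha$. So $\E|\nabla\fh|^2\le C$ there. Integrating across the rectangle gives $\E(\fh\circ\varrho_\omega-\fh)^2\le C\zeta^2$. Hence
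\[
\E\|g\|_\nabla^2\le C\zeta\ell=o(1),
\]
and the law of $h^\Omega+g$ is within $o(1)$ of that of $h$ in total variation.

Near $N_\omega$, the field $h^\Omega+g$ equals $h\circ\varrho_\omega$ if $\omega\in\Omega$, and equals $h$ otherwise. By locality and covariance, passing to this field exchanges $D^+_\omega$ and $D^-_\omega$ exactly for $\omega\in\Omega$. So the event obtained from $E$ by reversing the inequalities indexed by $\Omega$ has probability $\PP[E]+o(1)$. These $2^8$ events cover the probability space.
\end{proof}

Call a path from $p_\omega$ to depth $s_*+b$ \emph{efficient} if its length is at most $D(p_\omega,0)+3e^{-s_*-b}$. Assume $\cR$, and let $\Pi$ be efficient with endpoint $y$. Then $\Pi\subset B(0,1)$ by (R1), and for $u$ on $\Pi$,
\[
\len\Pi[u,y]\le D(u,0)+3e^{-s_*-b}\le D(u,y)+6e^{-s_*-b}.
\]
Thus Lemma \ref{lem:angle} applies to $\Pi$ with $\beta=\sigma$ and $\rho=e^{-s_*-1}$.

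\begin{lemma}\label{lem:notie}
With probability $1-o(1)$, no two efficient paths from the same $p_\omega$ have points of depth $s_*$ whose angles differ by $\kappa$ or more.
\end{lemma}

\begin{proof}
Cover the circle of depth $s_*$ by at most $C/\kappa$ balls centered on it, of radius $\kappa e^{-s_*}/20$. Suppose that $\cR$ holds and two such paths exist. By Lemma \ref{lem:angle}, there is a ball $B$ in the cover such that one path meets $B$ and the other avoids $3B$.

Among paths from $p_\omega$ to depth $s_*+b$, let $T$ be the infimal length of those meeting $B$, and $T'$ that of those avoiding $3B$. Both are within $3e^{-s_*-b}$ of $D(p_\omega,0)$. By (R1), $\cross(B)\ge\kappa e^{-s_*}/40$, so $|T-T'|\le Ce^{-b}\kappa^{-1}\cross(B)$. By Lemma \ref{lem:anti} and a union bound, this has probability at most $Ce^{-b}\kappa^{-2}\gamma^{-1}=o(1)$.
\end{proof}

\subsection{Thin valleys: Proof of Lemma \ref{lem:steer}}

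Put $r=e^{-(\ell-4b)}$. The \emph{valley} at $\omega$ is the set of points with modulus in $[r,4r]$ and offset in $[3\kappa,5\kappa]$. Its \emph{floor} is the part with modulus in $[3r/2,7r/2]$ and offset in $[7\kappa/2,9\kappa/2]$.

Let $\Lambda=C_1\kappa^2/\xi$, where the constant $C_1$ is chosen in Step 3. Take a smooth $f$ with values in $[-\Lambda,0]$ that is supported in the eight valleys, equals $-\Lambda$ on their floors, and has $|\nabla f|\le C\Lambda/(\kappa r)$. Then
\[
\|f\|_\nabla^2\le C\Lambda^2/\kappa\le CC_1^2\gamma^{-0.17}.
\]

Assume $\cR$, $E$ and the conclusion of Lemma \ref{lem:notie}. We show that $h+f\in M_0$. The event $\NR(2b)$ holds and is unaffected by $f$. Let $P$ be a $(2b,\ell-2b)$-crossing for the field $h+f$, running from $x$ to $y$, with $\arg x\in I_i(\kappa)$. It stays deeper than $2b-3$.

Since $-\Lambda\le f\le0$, tautness and \eqref{eq:hole} give, for all $u,v$ on $P$,
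\begin{align}
\len P[u,v]&\le e^{C_1\kappa^2}\big(D(u,v)+11e^{-\ell}\big),\label{eq:coarse}\\
\len P[u,v]&\le D(u,v)+11e^{-\ell}\qquad\text{if $f=0$ on }P[u,v].\label{eq:fine}
\end{align}
By \eqref{eq:coarse}, Lemma \ref{lem:angle} applies with $\beta=\gamma^{0.6}$ and $\rho=e^{-(\ell-2b)}$. So all points of $P$ of depth at most $\ell-2b$ have angle within $C\gamma^{0.3}$ of $\arg x$. In particular the trunk lies in $\sC_i$, and $P$ can meet only the valleys at $\theta_i\pm\alpha$.

Let $y_0$ be the end of the trunk. We must show that its offset from each of $\theta_i\pm\alpha$ is at least $2\kappa$.

\medskip\noindent\textbf{Step 1: paths that meet a valley.}
Suppose that $P$ meets a valley. Let $u$ be its last point in one, say the valley at $\omega$. By \eqref{eq:coarse} and (R1), $P[y_0,y]$ is too short to reach a valley, so $u$ comes before $y_0$. By \eqref{eq:fine}, Lemma \ref{lem:angle} applies to $P[u,y]$ with $\beta=\sigma$. Thus the angles of $u$ and $y_0$ differ by at most $C\sigma b<\kappa$. The offset of $y_0$ from $\omega$ lies in $[2\kappa,6\kappa]$, so $\arg y_0\in I_i(2\kappa)$.

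From now on $P$ avoids the valleys, and Lemma \ref{lem:angle} applies to all of $P$ with $\beta=\sigma$. Fix $\omega\in\{\theta_i\pm\alpha\}$ and measure offsets from it.

\medskip\noindent\textbf{Step 2: the barrier.}
Let $x'$ be the first point of $P$ of depth $s_*$. We claim that its offset is at least $-\kappa$.

By (R3) and Lemma \ref{lem:angle}, the geodesic from $p_\omega$ to $0$, stopped at depth $s_*+b$, lies in $N_\omega$. So $\min(D_\omega^+,D_\omega^-)<D(p_\omega,0)$. On $E$ there is therefore a path $\Pi\subset N_\omega$ from $p_\omega$ to depth $s_*+b$, with $\len\Pi\le D(p_\omega,0)$, that has a point of depth $s_*$ and offset $\ge0$. It is efficient. By Lemma \ref{lem:angle}, its points of depth $2b$ have offset less than $\kappa$, and its points of depth $s_*$ have offset greater than $-\kappa$.

Suppose that $x'$ has offset less than $-\kappa$. Extend $P[x,x']$ by a circular arc from $x$ in the direction of increasing offset, and by one from $x'$ in the direction of decreasing offset. This gives a curve joining the rays of angles $\omega\pm1$, lying between them and at depths in $(2b-3,s_*]$. The path $\Pi$ must meet this curve, and it avoids the two arcs. So it meets $P[x,x']$ at some point $u$.

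Follow $\Pi$ up to $u$, and then follow $P$ until it reaches depth $s_*+b$. By \eqref{eq:fine} and (R3), the resulting path has length at most
\[
\len\Pi+2.3e^{-s_*-b}+11e^{-\ell}.
\]
It is therefore efficient, and it passes through $x'$. Together with $\Pi$, it contradicts Lemma \ref{lem:notie}.

\medskip\noindent\textbf{Step 3: a shortcut.}
Suppose that $y_0$ has offset less than $2\kappa$. By Step 2 and Lemma \ref{lem:angle}, all points of $P$ with depth in $[s_*,\ell-2b]$ then have offset in $[-2\kappa,3\kappa]$.

Let $u$ and $v$ be the first points of $P$ with moduli $4r$ and $r$. Let $y_1$ and $y_2$ have offset $4\kappa$ and moduli $3r$ and $2r$. Both $F_0(u,y_1,y_2)$ and $F_0(u,y_2,v)$ are $O(\kappa^2)$. By (R1) and (R2),
\[
D(u,y_1)+D(y_1,y_2)+D(y_2,v)\le D(u,v)+C_2\kappa^2r,
\]
where $C_2$ does not depend on $C_1$. By (R1), the three corresponding geodesics lie in $U=U(2b,\ell-2b)$.

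The geodesic from $y_1$ to $y_2$ has a subpath crossing the annulus $\{r/3\le|\cdot-y_1|\le2r/3\}$, of length at least $r/4$. Each point $v'$ of this subpath has $F(y_1,v',y_2)=0$. By (R2) it is within $C\sigma r$ of $[y_1,y_2]$, and so it lies in the floor. Adding $f$ thus shortens the subpath by at least $C_1\kappa^2r/8$. Choosing $C_1>8C_2$, we obtain
\[
D_{h+f}(u,v;U)<D(u,v)\le\len_{h+f}P[u,v].
\]
This contradicts the tautness of $P$.

We have shown that $h+f\in M_0$. Lemmas \ref{lem:reflect} and \ref{lem:notie} now give the probability bound. \qed

\section{Hausdorff dimension of the networks: Proof of Theorem \ref{thm:main}}\label{sec:dim}

\subsection{Proof of the upper bound}

Let $\cZ_j$ be the set of pairs joined by geodesics $P_0,\dots,P_j$ such that no $P_i$ is contained in the union of the earlier ones. Both of our sets lie in $\cZ_3$, so the next proposition gives the upper bound. The case $j=4$ will later exclude unwanted geodesics.

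\begin{prop}\label{prop:upper}
Almost surely, $\dim\cZ_j\le4-j(1-2\gamma)$ for $j=3,4$.
\end{prop}

\begin{proof}
Given $(z,w)\in\cZ_j$, we can choose rational balls $B_1,\dots,B_j$ such that $P_i$ meets $B_i$ and $P_0,\dots,P_{i-1}$ avoid $3B_i$. We can also make the closures of the $3B_i$ disjoint from each other and from $\{z,w\}$. By countability we may fix the balls, and restrict $(z,w)$ to a closed cube in $\C^2$ whose two projections avoid these closures. Adding a constant to $h$ does not change geodesics, so we may normalize $h$ on a distant circle.

Let $T_i(z,w)$ be the infimal length of paths from $z$ to $w$ that avoid $3B_k$ for all $k>i$ and, if $i\ge1$, meet $B_i$. For the pairs under consideration, $T_0=\dots=T_j$.

Fix a deterministic $\Xi$. Work on the event that \eqref{eq:holder} holds on a large ball and $\cross(B_i)\ge\Xi^{-1}$ for all $i$. Divide the cube into cubes of small side $\varepsilon$. Appending short geodesics shows that each $T_i$ varies by at most $C\Xi\varepsilon^{1-2\gamma}$ on each of them. So if a small cube contains one of our pairs, then at its center
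\[
|T_i-T_0|\le C\Xi^2\varepsilon^{1-2\gamma}\cross(B_i),\qquad1\le i\le j .
\]
The variable $T_0$ is $\cG_{B_k}$-measurable for all $k$, and the $i$th event is $\cG_{B_k}$-measurable for $k>i$. Apply Lemma \ref{lem:anti} for $i=j,\dots,1$ in turn. The expected number of such small cubes is at most $C_{\gamma,\Xi}\,\varepsilon^{-4+j(1-2\gamma)}$. Fatou's lemma gives the dimension bound on our event, and we let $\Xi\to\infty$.
\end{proof}

\subsection{Four channels}

We treat both networks together. Let $p=-10$ and $q=10$. Choose simple polygonal paths $\Gamma_1,\dots,\Gamma_4$ from $p$ to $q$, of the same Euclidean length $\sL$, such that $\Gamma_i\cap B(p,3)$ is the radius in direction $\theta_i$.
\begin{itemize}
\item In case $(4,4)$, the paths meet only at $p$ and $q$, and $\Gamma_i\cap B(q,3)$ is the radius in direction $\theta_{5-i}$.
\item In case $(4,3)$, the same holds except that $\Gamma_4$ joins $\Gamma_3$ away from the two discs and follows it to $q$.
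\end{itemize}
Nested arches, lengthened by zigzags where necessary, have these properties.

Choose points $o_i\in\Gamma_i$ and $o\in\Gamma_3$, with $o$ on the shared part in case $(4,3)$, and choose a small $\rho>0$. Put $O_i=B(o_i,2\rho)$. We arrange that:
\begin{itemize}
\item the balls $O_1,\dots,O_4$, $B(o,5\rho)$, $B(p,3)$ and $B(q,3)$ have disjoint closures;
\item $\overline{O_i}$ meets no $\Gamma_j$ with $j\ne i$;
\item $\oB(o,5\rho)$ meets $\bigcup_j\Gamma_j$ in a diameter, whose ends we count as consecutive vertices.
\end{itemize}
Let $\psi_i$ be smooth with values in $[0,1]$, supported in $O_i$, and equal to $1$ on $B(o_i,\rho)$. Set
\[
\sK=\oB(p,2)\cup\oB(q,2)\cup\oB(o,\rho)\cup\bigcup_i\Gamma_i,
\]
and fix $R\ge20$ with $\sK\subset B(0,R/10)$. The shortest Euclidean paths from $p$ to $q$ in $\sK$ are exactly the $\Gamma_i$. We say that two paths are \emph{$\eta$-close} if the infimum of their uniform distance over reparametrizations is at most $\eta$.

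\begin{lemma}\label{lem:tube}
For each $\eta>0$ there is $\hat\eta\in(0,\eta)$, independent of $\gamma$, with the following property. Suppose that $D$ is within $\hat\eta$ of the Euclidean metric on $B(0,R)$. Let $P$ be a path from $B(p,\hat\eta)$ to $B(q,\hat\eta)$ in the $\hat\eta$-neighborhood of $\sK$, with $\len P\le\sL+\hat\eta$. Then $\len P\ge\sL-\eta$, and $P$ is $\eta$-close to some $\Gamma_i$.
\end{lemma}

\begin{proof}
Otherwise take a sequence of counterexamples with $\hat\eta\to0$, parametrized by length. They satisfy $|P(s)-P(t)|\le|s-t|+\hat\eta$. A subsequence converges uniformly to a $1$-Lipschitz path in $\sK$ from $p$ to $q$, of duration at most $\sL$. This limit must be some $\Gamma_i$ run at unit speed, a contradiction.
\end{proof}

Fix a small $\eta_1<\min(\rho,e^{-5})/10$, and say that a path has \emph{type $i$} if it is $\eta_1$-close to $\Gamma_i$. We take $\eta_1$ so small that the following hold for paths from $z$ to $w$.
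\begin{enumerate}[(T1)]
\item A path of type $i$ meets $B(o_i,\rho/2)$ and avoids $O_j$ for $j\ne i$.
\item It meets $\partial B(z,e^{-5})$ and $\partial B(w,e^{-5})$ only at angles within $\alpha/2$ of the directions of the corresponding radii of $\Gamma_i$.
\item Paths of different types are disjoint outside $B(z,e^{-5})\cup B(w,e^{-5})$. For types $3$ and $4$ in case $(4,3)$, this is required only within $B(p,2)$.
\end{enumerate}

Let $\eta_0=\hat\eta_1$ and $c_0=\rho/4$. Choose $t_*>0$, then $t_1\in(0,t_*)$, and then $\eta>0$, each small enough that
\begin{equation}\label{eq:consts}
(\sL+\eta)e^{t_*}<\sL+\eta_0,\qquad(\sL+\eta)e^{t_1}<\sL-\eta+c_0t_*,\qquad2\eta<c_0t_1 .
\end{equation}
Put $\eta'=\min(\hat\eta,\eta_0)/10$ and $X=\oB(p,\eta')\times\oB(q,\eta')$. None of these choices depends on $\gamma$.

A \emph{wall} is a function $f\ge0$ in $C_c^\infty$ that vanishes on $\oB(p,2)\cup\oB(q,2)$. Given a wall, $x=(z,w)\in X$ and $t\in[0,t_*]$, define
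\[
T_i(x;t)=\min\big\{\len_{h+f+t\psi_i/\xi}P:\ P\text{ runs from $z$ to $w$ and avoids $O_j$ for all }j\ne i\big\}.
\]
The minimum is attained by compactness. Minimizers are $B(z,1)$-taut and $B(w,1)$-taut, because the added function is non-negative and vanishes on these balls. For $\bt=(t_2,t_3,t_4)\in[0,t_*]^3$, let
\[
h^\bt=h+f+\xi^{-1}\sum_{i=1}^4t_i\psi_i .
\]
Let $\Good_f$ be the event that the following hold for all $x=(z,w)$, $t$ and $\bt$.
\begin{enumerate}[(G1)]
\item $T_i(x;t)\le\sL+1$, and every minimizer for $T_i(x;t)$ has type $i$.
\item For $i=2,3,4$, there is a unique $\tau_i(x)\in[0,t_*]$ with $T_i(x;\tau_i(x))=T_1(x;t_1)$.
\item $D_{h^\bt}(z,w)=\min_iT_i(x;t_i)$.
\item In case $(4,3)$, one point $o_*\in B(o,\rho)$, not depending on $x$ or $t$, lies on all minimizers of types $3$ and $4$.
\end{enumerate}
By Weyl scaling and (G1), on this event
\begin{equation}\label{eq:lip}
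|T_i(x;t)-T_i(x;t')|\le C|t-t'| .
\end{equation}

\begin{lemma}\label{lem:good}
There is a countable family of walls such that $\PP[\bigcup_f\Good_f]=1-o(1)$.
\end{lemma}

\begin{proof}
Fix a countable set of non-negative functions in $C_c^\infty$ such that, for any two disjoint compact sets and any $N$, some member vanishes on the first set and exceeds $N$ on the second. We use the walls in this set, and work on the event of Proposition \ref{prop:conc}(i).

\medskip\noindent\textbf{Step 1.}
Let $\Pi_i$ be the concatenation of the $D$-geodesics between consecutive vertices of $\Gamma_i$. Each of these geodesics is $o(1)$-close to its segment, and $\len\Pi_i=\sL+o(1)$. Define $\sK^*$ like $\sK$, with $\Pi_i$ in place of $\Gamma_i$.

For each $\varepsilon<\eta'$, we can choose a wall $f$ that vanishes on $\sK^*$ and is very large on $\{\varepsilon/2\le\operatorname{dist}(\cdot,\sK^*)\le\varepsilon\}$. We make it so large that every path crossing this shell has $(h+f)$-length greater than $\sL+1$.

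Joining $z$ and $w$ to $\Pi_i$ by short geodesics gives
\[
T_i(x;t)\le(\sL+3\eta')e^t\le(\sL+\eta)e^t<\sL+\eta_0 .
\]
So minimizers stay within $\varepsilon$ of $\sK^*$. By Lemma \ref{lem:tube} each has a type, and by (T1) this type is $i$. This proves (G1). In the same way, each $D_{h^\bt}$-geodesic from $z$ to $w$ has some type $i$, and hence avoids $O_j$ for $j\neq i$. This proves (G3).

Lemma \ref{lem:tube} also gives $T_i(x;0)\ge\sL-\eta$. A path of type $i$ has $D$-length at least $c_0$ in $\{\psi_i=1\}$. Therefore $T_i(x;t')-T_i(x;t)\ge c_0(t'-t)$ for $t'>t$. Now \eqref{eq:consts} yields $T_i(x;0)<T_1(x;t_1)<T_i(x;t_*)$, and (G2) follows by continuity.

\medskip\noindent\textbf{Step 2.}
We show that (G4) holds if $\varepsilon$ is small enough, depending on $h$. Let $\Pi^*$ be the unique geodesic between the ends of the diameter of $B(o,5\rho)$, and let $o_*$ be its midpoint. Then $|o_*-o|=o(1)$.

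If the claim fails, there are $i\in\{3,4\}$, numbers $\varepsilon_n\to0$ with walls $f_n$, and minimizers $P_n$ of type $i$ that avoid $o_*$. Pass to a subsequence along which their parameters converge to some $(x,t)$, and $P_n$ converges uniformly to a path $P\subset\sK^*$ of type $i$. Each $f_n$ is non-negative and vanishes on $\sK^*$. By lower semicontinuity of length, $P$ minimizes $\len_{h+t\psi_i/\xi}$ among the paths in $\sK^*$ with the same endpoints that avoid the $O_j$, $j\ne i$.

The path $P$ passes within $2\eta_1$ of the two points of the diameter at distance $2\rho$ from $o$, say at $u$ and $u'$. Since $P\subset\sK^*$, these points lie on $\Pi^*$. The arc $\Pi^*[u,u']$ is the unique $D$-geodesic between them. It lies in $B(o,3\rho)$ and has $o_*$ in its interior. By minimality, $P$ follows this arc.

Hence subpaths of the $P_n$ converge to a short subarc of $\Pi^*$ around $o_*$. The $D$-geodesics between points of $B(o,\rho/10)$ stay in $B(o,\rho)$, where the added functions vanish. So by minimality these subpaths are $D$-geodesics. Theorem \ref{thm:BK} now gives $o_*\in P_n$ for large $n$, a contradiction.
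\end{proof}

\subsection{Proof of the lower bound}

For $x=(z,w)\in X$, write $L_n(x)=L_n(z)L_n(w)$ and $\nu_n(dx)=L_n(x)\,dx$. Let $x'=(z',w')$ with $z\neq z'$ and $w\ne w'$. Apply Proposition \ref{prop:star}(c) with radius $|z-z'|/5$ at $z$ and $z'$, and with radius $|w-w'|/5$ at $w$ and $w'$. The four balls are disjoint, so conditioning on their complements in turn gives
\begin{equation}\label{eq:two}
\E[L_n(x)L_n(x')]\le C\big(|z-z'|\,|w-w'|\big)^{-4\delta}.
\end{equation}
Thus $\E[\nu_n(X)^2]\le C$, while Proposition \ref{prop:star}(b) gives $\E\nu_n(X)\ge c$. Both constants are independent of $\gamma$ and $n$. By Cauchy--Schwarz, every event of probability close enough to $1$ carries at least $c/2$ of this first moment.

Now fix a small $\gamma$. For the rest of this section, constants may depend on it. By Lemma \ref{lem:good}, a finite union of the events $\Good_f$ has probability close to $1$. This remains true if we also require \eqref{eq:holder} on $B(0,R)$ with a large deterministic $\Xi$. So there is a deterministic wall $f$ such that the event $G=\Good_f\cap\{\eqref{eq:holder}\text{ holds on }B(0,R)\}$ satisfies
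\begin{equation}\label{eq:first}
\E[\one_G\,\nu_n(X)]\ge c\quad\text{for infinitely many }n .
\end{equation}
Write $\tau=(\tau_2,\tau_3,\tau_4)$. The remaining estimate says that the values of $\tau$ are well spread.

\begin{lemma}\label{lem:pair}
Let $n\ge3$, let $x,x'$ be as above, and put $d=\max(|z-z'|,|w-w'|)$. Then
\[
\E\Big[\one_G\,\one\big\{|\tau(x)-\tau(x')|_\infty\le2/n\big\}L_n(x)L_n(x')\Big]
\le\frac{Cn^{-3}}{d^{2+4\gamma}\,|z-z'|^{1+2\gamma+4\delta}\,|w-w'|^{4\delta}} .
\]
\end{lemma}

We finish the proof of the theorem before proving this lemma.

\begin{proof}[Proof of Theorem \ref{thm:main}: lower bound]
Put $\Delta=1-\gamma^{1/10}$, so that $\Delta<1-6\gamma-8\delta$.

\medskip\noindent\textbf{Step 1: a measure on a level set.}
Let $\bt$ be uniform on $[0,t_*]^3$ and independent of $h$. For large $n$ satisfying \eqref{eq:first}, define
\[
m_n(dx)=n^3\,\one_G\,\one\{|\tau(x)-\bt|_\infty\le1/n\}\,\nu_n(dx).
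\]
Integrating over $\bt$ gives $\E m_n(X)\ge c$. Integrating over $\bt$ and using Lemma \ref{lem:pair} gives
\[
\E\iint\frac{m_n(dx)\,m_n(dx')}{|x-x'|^\Delta}\le C\sum_{k\ge0}2^{-k(1-6\gamma-8\delta-\Delta)}\le C,
\]
where the $k$th term comes from the region $d\asymp2^{-k}$. In particular $\E[m_n(X)^2]\le C$.

By the Paley--Zygmund and Markov inequalities, with probability bounded below, $m_n$ has mass at least $c$ and $\Delta$-energy at most $C$. With positive probability this happens for infinitely many $n$. A subsequential weak limit $m$ is then non-zero and has finite $\Delta$-energy. By Frostman's criterion, its support has dimension at least $\Delta$.

\medskip\noindent\textbf{Step 2: four geodesics.}
Let $(z,w)$ be in the support of $m$. Along a subsequence there are $x_n\to(z,w)$ with $L_n(x_n)>0$ and $|\tau(x_n)-\bt|_\infty\le1/n$. By Fubini's theorem, we may choose them so that Proposition \ref{prop:star}(a) holds at both coordinates.

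Take minimizers for $T_i(x_n;t_i)$, $1\le i\le4$. By (G2), (G3) and \eqref{eq:lip}, their $h^\bt$-lengths all converge to $D_{h^\bt}(z,w)$. Along a further subsequence, they converge to $D_{h^\bt}$-geodesics $P_i$ of type $i$ from $z$ to $w$.

By (T2) and Proposition \ref{prop:star}(a), we have $P_i\cap B(z,e^{-5})\subset z+\sC_i$, and the corresponding inclusion holds at $w$. Together with (T3) and (G4), this gives the following property.
\begin{enumerate}
\item[$(*)$] There are four geodesics from $z$ to $w$ that meet pairwise only at $z$ and $w$, with one exception in case $(4,3)$. In that case, $P_3$ and $P_4$ have no common point other than $z$ near $z$, but they share a point other than $z$ and $w$.
\end{enumerate}

Thus for some deterministic $\bt$, with positive probability the pairs satisfying $(*)$ for $h^\bt$ form a set of dimension at least $\Delta$. Since $h^\bt-h$ is a deterministic function in $C_c^\infty$, the same holds for $h$.

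\medskip\noindent\textbf{Step 3: no other geodesics.}
By Proposition \ref{prop:upper}, $\dim\cZ_4\le8\gamma<\Delta$, so we may discard $\cZ_4$. For a remaining pair satisfying $(*)$, every geodesic lies in $P_1\cup\dots\cup P_4$. In case $(4,4)$, the pair therefore belongs to $\cN_{4,4}$.

In case $(4,3)$, let $u$ be the first common point of $P_3$ and $P_4$ after $z$. Let $P'$ be the geodesic that follows $P_4$ up to $u$ and $P_3$ afterwards. If $P_3$ and $P_4$ differed after $u$, the sequence $P_1,P_2,P_3,P',P_4$ would put the pair in $\cZ_4$. So they agree after $u$, and the pair belongs to $\cN_{4,3}$.

Each of the two sets thus has dimension at least $\Delta$ with positive probability. Its dimension is a translation invariant function of $h$ modulo constants. By ergodicity, it is almost surely constant.
\end{proof}

It remains to prove Lemma \ref{lem:pair}. The idea is to find small balls in which the field affects just one of the competing routes.

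\begin{proof}[Proof of Lemma \ref{lem:pair}]
If $d\le1/n$, the bound follows from \eqref{eq:two}. So assume $d>1/n$. Then $e^{-n}\le d/5$.

\medskip\noindent\textbf{Step 1: separating the cones.}
Let $y\ne y'$ be points at distance $r$. We claim that for each $k\in\{1,\dots,4\}$ there are $u_k\in\{y,y'\}$ and $s_k\in[1/4,1/2]$ with the following property. The ball of radius $20\alpha r$ around $u_k+s_kre^{\mathrm i\theta_k}$ meets none of the eight cones $y+\sC_j$, $y'+\sC_j$ except $u_k+\sC_k$.

Choose $u_k$ so that the vector from $u_k$ to the other point has non-negative inner product with $e^{\mathrm i\theta_k}$. The other translate of $\sC_k$ is then at distance at least $0.9r$ from $u_k$. Inside $B(u_k,r)$, each of the six remaining cones lies within $4\alpha r$ of a line making an angle at least $\pi/5$ with the direction $\theta_k$. Each therefore excludes a set of values of $s_k$ of length at most $100\alpha$. Since $600\alpha<1/4$, the claim follows.

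Attach to the cone $u_k+\sC_k$ the ball $B$ with the same center and radius $2\alpha r$. It contains the whole arc of that cone at distance $s_kr$ from the apex. The four balls $3B$ are disjoint from each other and from $B(y,r/5)\cup B(y',r/5)$.

\medskip\noindent\textbf{Step 2: choosing the balls.}
Assume first that $|z-z'|>1/n$. Apply Step 1 to $\{z,z'\}$ and to $\{w,w'\}$. Let $B_4$ be the ball attached to the cone of type $4$ at the end $\{z,z'\}$. Let $B_2$ and $B_3$ be the balls attached to the cones of types $2$ and $3$ at an end where the separation equals $d$. For $i=2,3,4$, let $x_i\in\{x,x'\}$ be the pair containing the apex of the cone of $B_i$, and let $x_i'$ be the other pair.

Types $1,2,3$ use distinct cones at both ends, and all four types use distinct cones at the end $\{z,z'\}$. Also, each $3B_i$ lies within distance $e^{-5}$ of both points at its end. So on $G\cap\{L_n(x)L_n(x')>0\}$, Proposition \ref{prop:star}(a) and (T2) give the following. For $y\in\{x,x'\}$ and $i\ge\max(j,2)$, every minimizer for $T_j(y;t)$
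\begin{equation}\label{eq:restrict}
\text{meets $B_i$ if $(j,y)=(i,x_i)$, and avoids $3B_i$ otherwise.}
\end{equation}

Define $\widetilde T_j(y;t)$ as the infimum defining $T_j(y;t)$, restricted to paths that satisfy \eqref{eq:restrict} for all these $i$. Let $\tilde\tau_i$ be the least $t\in[0,t_*]$ with $\widetilde T_i(x_i';t)=\widetilde T_1(x_i';t_1)$, or $0$ if there is none. On the event just mentioned, $\widetilde T=T$ and $\tilde\tau_i=\tau_i(x_i')$.

\medskip\noindent\textbf{Step 3: resampling.}
Put $r_2=r_3=d$ and $r_4=|z-z'|$. By \eqref{eq:lip} and \eqref{eq:holder}, whenever the random variable in the lemma is non-zero, the events
\[
E_i=\Big\{\big|\widetilde T_i(x_i;\tilde\tau_i)-\widetilde T_1(x_i;t_1)\big|\le Cn^{-1}r_i^{-1-2\gamma}\cross(B_i)\Big\},\qquad i=2,3,4,
\]
all occur. Bound the four weights by their local versions, as in the proof of \eqref{eq:two}.

The local weights are $\cG_{B_i}$-measurable for each $i$. So are $\tilde\tau_i$, $\widetilde T_1(x_i;t_1)$ and the events $E_j$ with $j<i$. We can therefore apply Lemma \ref{lem:anti} for $i=4,3,2$ in turn, gaining a factor $Cn^{-1}r_i^{-1-2\gamma}$ each time. The product of the local weights has mean at most $1$, and the bound follows.

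Finally, if $|z-z'|\le1/n$, omit $B_4$ and $E_4$ from the argument. The factor $n^{-1}|z-z'|^{-1-2\gamma}$ is then at least $1$, so the same bound holds.
\end{proof}

\appendix

\section{Concentration of distances: Proof of Proposition \ref{prop:conc}}\label{sec:app}

We control the fluctuations of a distance through the spread of its geodesic, an idea used for the approximating metrics in \cite{DDDF}. For small $\gamma$, the resulting inequality bounds an exponential moment by a small power of itself.

For a compactly supported signed measure $\mu$ of total mass zero, let
\[
\cE(\mu)=-\iint\log|u-v|\,\mu(du)\mu(dv).
\]
On measures of finite energy, $\cE^{1/2}$ is the norm dual to $\|\cdot\|_\nabla$. Let $\mu_{xy}$ be $D$-length on the geodesic from $x$ to $y$, normalized to have mass one. It has finite logarithmic energy by \eqref{eq:holder}. Let $\mathsf m$ be the uniform probability measure on the unit circle. We write $\|\cdot\|_k$ for the $L^k$ norm.

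\begin{lemma}\label{lem:pisier}
Let $(Z,\mu)$ be either $(\log D(0,1),\ \mu_{01}-\mathsf m)$ or
\[
\big(F(x,v,y),\ \ \vartheta\mu_{xv}+(1-\vartheta)\mu_{vy}-\mu_{xy}\big),\qquad\vartheta=\frac{D(x,v)}{D(x,v)+D(v,y)} .
\]
Then for $\lambda\in\R$ and $k\ge1$,
\[
\E e^{\lambda(Z-\E Z)}\le\E e^{2\lambda^2\xi^2\cE(\mu)},\qquad\|Z-\E Z\|_k\le C_k\,\xi\,\|\cE(\mu)^{1/2}\|_k .
\]
\end{lemma}

\begin{proof}
Write $h=\sum_ng_n(\varphi_n-\int\varphi_n\,d\mathsf m)$. Here the $\varphi_n\in C_c^\infty$ form an orthonormal basis of the Dirichlet space modulo constants, and the $g_n$ are independent standard Gaussians. Condition on $(g_n)_{n>N}$.

By Weyl scaling, each $\log D(x,y)$ is a Lipschitz function of $(g_1,\dots,g_N)$. It is bounded above by the logarithm of the length of any fixed path, with equality when that path is a geodesic. So at points of differentiability, its $n$th partial derivative is $\xi\int\varphi_n\,d(\mu_{xy}-\mathsf m)$. Hence $\partial_nZ=\xi\int\varphi_n\,d\mu$, and Bessel's inequality gives $|\nabla Z|^2\le\xi^2\cE(\mu)$.

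The Maurey--Pisier inequality \cite[Theorem 2.2]{Pis} states that
\[
\E\Phi(Z-\E Z)\le\E\Phi\big(\tfrac\pi2\langle\nabla Z,g'\rangle\big)
\]
for convex $\Phi$ and a Lipschitz function $Z$ of a standard Gaussian vector, where $g'$ is an independent copy of that vector. This gives both bounds with $\E[Z\mid(g_n)_{n>N}]$ in place of $\E Z$. These conditional means converge to $\E Z$ almost surely, and Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conc}]
Let $Z=\log D(0,1)$, which has mean zero. By covariance,
\begin{equation}\label{eq:Y}
Y(x,y):=\log\frac{D(x,y)}{|x-y|}=(a-1)\log|x-y|+\xi h_{|x-y|}(x)+Z_{xy},
\end{equation}
where $Z_{xy}$ has the law of $Z$. The variable $h_r(x)$ is centered Gaussian, with variance at most $C(1+|\log r|+\log(1+|x|))$.

\medskip\noindent\textbf{Step 1: a H\"older bound uniform in $\gamma$.}
Let $M=\E e^{100Z}+\E e^{-100Z}$, which is finite for small $\gamma$ and is at least $2$. By \eqref{eq:Y}, \eqref{eq:a} and Cauchy--Schwarz,
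\[
\E D(x,y)^{50}\le CM(1+|x|)|x-y|^{49}\quad(|x-y|\le10),\qquad\E D(0,v)^{-50}\le CM|v|^{-49}\quad(|v|\ge1).
\]
Let $K\ge2$ be the least number such that
\begin{equation}\label{eq:K}
D(x,y)\le K(1+|x|)^{1/4}|x-y|^{1/2}\quad(|x-y|\le1),\qquad D(0,v)\ge K^{-1}|v|^{1/2}\quad(v\in\Z^2).
\end{equation}
Apply Kolmogorov's chaining argument on the square of side $4$ around each lattice point, and sum over lattice points. This gives
\[
\E K^{50}\le C+CM\sum_{v\in\Z^2}\big((1+|v|)^{1-50/4}+(1+|v|)^{25-49}\big)\le CM .
\]

Let $P:[0,1]\to\C$ be the geodesic from $0$ to $1$, run at constant speed. Its length lies in $[K^{-1},K]$. If $v$ is the lattice point nearest to a point of $P$, then
\[
K^{-1}|v|^{1/2}\le K+K(1+|v|)^{1/4}.
\]
So $P\subset B(0,CK^8)$. The first bound in \eqref{eq:K} now gives
\begin{equation}\label{eq:frost}
-\log|P(s)-P(t)|\le C\log K+2\log\frac1{|s-t|}.
\end{equation}
It follows that
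\begin{equation}\label{eq:en}
\cE(\mu_{01}-\mathsf m)=-\iint\log|P(s)-P(t)|\,ds\,dt+2\int\log_+|P(s)|\,ds\le C\log K .
\end{equation}
Lemma \ref{lem:pisier} and Jensen's inequality yield $M\le2\E K^{C\xi^2}\le2(CM)^{C\xi^2/50}$. Since $M$ is finite, we get $M\le C$ for small $\gamma$. Consequently
\begin{equation}\label{eq:mom}
\E K^{50}\le C,\qquad\|Z\|_k\le C_k\gamma\quad\text{for every }k .
\end{equation}

\medskip\noindent\textbf{Step 2: proof of (i).}
Fix $A\ge1$ and a grid of spacing $\gamma^{2A+4}$ in $B(0,R+1)$. Outside an event of probability $O(\gamma^A)$, we have $K\le\gamma^{-A}$. In that case, moving two points to the grid changes their distance by $O(\gamma^2)$.

For distinct grid points, \eqref{eq:Y} and \eqref{eq:mom} give $\|Y(x,y)\|_k\le C_{k,A,R}\,\gamma\log(1/\gamma)$. The number of pairs is polynomial in $1/\gamma$. By Markov's inequality with large $k$, all of them satisfy $|Y|\le\gamma^{0.9995}$, except with probability $O(\gamma^A)$. This proves (i).

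\medskip\noindent\textbf{Step 3: nearly collinear triples.}
Let $\epsilon=\gamma^{0.499}$. Fix a triple $x,v,y$ in $B(0,2)$ with mutual distances at least $1/200$ and $F_0\le2\epsilon^2$. Let $\mu$ be the measure associated with $F$ in Lemma \ref{lem:pisier}.

By covariance, each of the three geodesics satisfies \eqref{eq:frost} and \eqref{eq:en}, with its own copy of $K$ and its own circle. Let $K'$ be the largest of these copies. Differences between the three circle measures have bounded energy, so we always have $\cE(\mu)\le C\log K'$.

We improve this on the event in (i). Let $v'$ be the point of $[x,y]$ nearest to $v$, so that $|v-v'|\le C\epsilon$. Let $P$ be the geodesic from $x$ to $v$, run at constant speed on $[0,1]$. By (i),
\[
|P(s)-(1-s)x-sv|^2=(1-s)|P(s)-x|^2+s|P(s)-v|^2-s(1-s)|x-v|^2=O(\epsilon^2).
\]
Thus $|P(s)-S(s)|\le C\epsilon$, where $S(s)=(1-s)x+sv'$. Write $\mathsf u_{xv'}$ for the uniform probability measure on $[x,v']$. Then
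\[
\cE(\mu_{xv}-\mathsf u_{xv'})=\iint\Big(2\log|P(s)-S(t)|-\log|P(s)-P(t)|-\log|S(s)-S(t)|\Big)ds\,dt .
\]
Where $|s-t|\ge C'\epsilon$, with $C'$ a large constant, the integrand is $O(\epsilon/|s-t|)$. Elsewhere the first term is negative, and \eqref{eq:frost} bounds the second. So this energy is at most $C\epsilon\log(K'/\gamma)$.

The same bound holds for $\mu_{vy}-\mathsf u_{v'y}$ and $\mu_{xy}-\mathsf u_{xy}$. Moreover $\mathsf u_{xy}=\vartheta'\mathsf u_{xv'}+(1-\vartheta')\mathsf u_{v'y}$ for some $\vartheta'$ with $|\vartheta'-\vartheta|\le C\epsilon$. By the triangle inequality, $\cE(\mu)\le C\epsilon\log(K'/\gamma)$ on the event in (i). That event has overwhelming probability, so Lemma \ref{lem:pisier} and \eqref{eq:mom} give
\begin{equation}\label{eq:Fconc}
\|F-\E F\|_k\le C_k\,\gamma\big(\epsilon\log(1/\gamma)\big)^{1/2}\le C_k\gamma^{1.249}.
\end{equation}

\medskip\noindent\textbf{Step 4: proof of (ii).}
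Put $\vartheta_0=|x-v|/(|x-v|+|v-y|)$ and $\mathsf H=-\vartheta_0\log\vartheta_0-(1-\vartheta_0)\log(1-\vartheta_0)$. We have
\[
F=F_0+\log\big(\vartheta_0e^{Y(x,v)}+(1-\vartheta_0)e^{Y(v,y)}\big)-Y(x,y).
\]
The logarithm differs from $\vartheta_0Y(x,v)+(1-\vartheta_0)Y(v,y)$ by at most $(Y(x,v)-Y(v,y))^2$, whose mean is $O(\gamma^2)$. Taking expectations with \eqref{eq:Y},
\[
\E F=F_0+(1-a)(\mathsf H-F_0)+O(\gamma^2)=F_0+(1-a)\mathsf H+O(\gamma^{1.99}).
\]
Combine this with \eqref{eq:Fconc} and the grid argument of Step 2. With overwhelming probability, every triple as in (ii) with $F_0\le\epsilon^2$ satisfies
\begin{equation}\label{eq:Ffinal}
|F-F_0-(1-a)\mathsf H|\le\gamma^{1.245}.
\end{equation}

Now take $x=-1/2$, $y=1/2$, and a point $v$ on the geodesic between them with $|x-v|=|v-y|$. Then $F=0$ and $\mathsf H=\log2$, and (i) gives $0\le F_0\le\epsilon^2$. So \eqref{eq:Ffinal} forces the deterministic bound $1-a\le2\gamma^{1.245}$. With \eqref{eq:a}, we conclude that $|F-F_0|\le C\gamma^{1.245}\le\sigma^2$ whenever $F_0\le\epsilon^2$.

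If instead $F_0>\epsilon^2$, then (i) gives $|F-F_0|\le C\gamma^{0.999}\le F_0/2$. This proves (ii).
\end{proof}

\end{document}
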